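\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Def}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator*{\Argmin}{Argmin}

\title{Optimality of Proximal Methods in Arbitrary Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent of the best dimension-free rate of convex
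minimization on the unit ball, for arbitrary norms and every order of
smoothness. Let $q\in[2,\infty]$ be the infimum of the degrees of uniformly
convex prox functions available in the given spaces. For convex functions
with Lipschitz continuous $p$-th derivative, $p\ge0$, the smallest error
after $k$ oracle calls is $k^{-p-(p+1)/q+o(1)}$. A deterministic method with
contracted steps attains this rate, and no randomized method improves it.
Thus a prox function captures all the acceleration that a norm permits. The
main new result is the lower bound, which was known for $\ell_r$-spaces and
spaces with a similar structure. We prove it in general by hiding the
objective in the blocks of a martingale. For feasible sets unrelated to the
norm, we characterize when dimension-free convergence and polynomial
acceleration are possible.
\end{abstract}

\noindent\textbf{Key words.} convex optimization, proximal method, oracle
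complexity, high-order algorithms, uniform convexity, martingales

\smallskip
\noindent\textbf{AMS subject classifications.} 90C25, 90C60, 68Q25, 46B20, 60G42

\section{Introduction}

The standard way to adapt an optimization method to a non-Euclidean norm goes
back to mirror descent \cite{NY}. One chooses a convex \emph{prox function}
$d$ on the feasible set $Q$ and makes steps of the form
\[
v_{k+1}\in\Argmin_{x\in Q}\bigl\{a_{k+1}\la g_k,x\ra+\beta_d(v_k;x)\bigr\},
\]
where $g_k$ is a subgradient of the objective and $\beta_d$ is the Bregman
divergence of $d$. The norm enters the analysis through the \emph{degree} $q$
of uniform convexity of $d$, that is, through a bound
$\beta_d(x;y)\ge\sigma\|x-y\|^q$.

When $Q$ is the unit ball, this gives the rate $O(k^{-1/q})$ for Lipschitz
functions \cite{NY} and, with acceleration, $O(k^{-1-2/q})$ for functions
with Lipschitz gradient \cite{NN,AGJ}. The contracting proximal methods of
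Doikov and Nesterov \cite{DN} pair a prox function of degree $p+1$ with a
tensor method of order $p$, and their outer iterations converge as
$O(k^{-p-1})$. For arbitrary $p$ and $q$, Contreras, Guzm\'an, and
Mart\'inez-Rubio \cite{CGM} obtained the rate
\begin{equation}\label{rate}
k^{-p-\frac{p+1}{q}},
\end{equation}
which contains all the previous ones.

Is \eqref{rate}, with the best available $q$, a property of the problem or
only of these methods? Matching lower bounds are known for the Euclidean norm
\cite{NY,ASS,GKNS}, for $\ell_r$-norms, and for spaces to which these cases
can be transferred, such as the Schatten classes \cite{GN,DG,CGM}. In
\emph{online} optimization, mirror descent is nearly optimal in every
geometry \cite{SST}. However, the online adversary may change the function at
every step, whereas the answers of an oracle must come from one convex
function. Sridharan \cite{Sr} proved near-optimality of mirror descent in the
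oracle model under additional assumptions on the space and raised the general
question. To our knowledge it has remained open, even for $p=0$. Recently it
was shown that prox functions are \emph{not} optimal for some feasible sets
that are much smaller than the unit ball \cite{Lo,MG}.

In this paper, we prove that on the unit ball the exponent in \eqref{rate} is
optimal for every family of norms in unbounded dimension and for every order
$p$, including for randomized methods. Equivalently, any fast method
certifies the existence of a good prox function, and this prox function then
serves for all orders of smoothness. In a Banach space, the exponent $p$ of
Frank--Wolfe-type schemes \cite{DN2} can be improved if and only if the space
is superreflexive.

Let us explain the idea for $p=0$. The classical hard function
\cite{NY,Ne} is
\begin{equation}\label{classical}
f(x)=\max_{1\le i\le m}\{\la g_i,x\ra-i\Delta\},\qquad \|g_i\|_*=1 .
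\end{equation}
It keeps the error at the level $\alpha$ for $m$ steps under two conditions.
First, each $g_i$ must almost vanish at the points chosen before it is
revealed. Second, some feasible point must satisfy $\la g_i,x\ra\le-\alpha$
for all $i$. In the Euclidean space, independent random directions have both
properties. A general space has no coordinates from which to draw such
directions.

We replace coordinates by time. Let $\tau_n$ be the largest root mean square
norm of a martingale in the dual space with $n$ increments of norm at most
one. By the work of Pisier \cite{Pi}, it grows roughly as $n^{1-1/q}$. Let
$G$ be the sum of a block of $b$ consecutive increments. At a point $x$ chosen
in advance, $\la G,x\ra$ is a scalar martingale sum, so that
\[
|\la G,x\ra|\approx\sqrt b,\qquad\text{while}\qquad
\|G\|_*\ \text{can be as large as}\ \tau_b\gg\sqrt b\quad(q>2).
\]
Hence long normalized blocks satisfy the first condition automatically. If a
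fast method exists, then the second condition must fail for every subsequence
of such blocks. This bounds the norm of their sum and leads to the inequality
\begin{equation}\label{intro-rec}
\tau_{kb}\le\rho_k\,\tau_b+60k^4\sqrt b ,
\end{equation}
where $\rho_k$ depends only on the errors of the best methods with fewer than
$k$ calls. Iterating \eqref{intro-rec} for one fixed $k$, we bound the growth
of $\tau_n$. From this bound we construct a prox function.

Section~\ref{sec-not} fixes the notation and the oracle model. In
Section~\ref{sec-up}, we give a short proof of the upper bound, which is
known in substance. Section~\ref{sec-low} contains the main new step,
inequality \eqref{intro-rec}. In Section~\ref{sec-main}, we construct the prox
function and obtain the final complexity bounds (Theorems~\ref{th-main}
and~\ref{th-gen}). Section~\ref{sec-ex} is devoted to examples, and
Section~\ref{sec-con} to open questions.

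\section{Notation}\label{sec-not}

Let $E$ be a finite-dimensional real space with an arbitrary norm $\|\cdot\|$
and unit ball $B$. Its dual space $E^*$ has the norm $\|\cdot\|_*$.
Multilinear forms carry the induced norm. We consider the problem
\begin{equation}\label{problem}
f^*=\min_{x\in Q}f(x),
\end{equation}
where $Q\subseteq B$ is a nonempty compact convex set. The main case is $Q=B$.

For an integer $p\ge0$, the class $\mathscr F_p$ consists of the convex, $p$
times differentiable functions $f:E\to\R$ with
\[
\|D^pf(x)-D^pf(y)\|\le\|x-y\|,\qquad x,y\in E .
\]
Thus $\mathscr F_0$ is the class of $1$-Lipschitz convex functions. Other
Lipschitz constants and radii are obtained by scaling. The Taylor polynomial
$\Omega_p(f,y;\cdot)$ of order $p$ at $y$ satisfies
\begin{equation}\label{taylor}
|f(z)-\Omega_p(f,y;z)|\le\frac{\|z-y\|^{p+1}}{(p+1)!},\qquad
\|\nabla f(z)-\nabla_z\Omega_p(f,y;z)\|_*\le\frac{\|z-y\|^{p}}{p!},
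\end{equation}
the second bound being used for $p\ge1$.

The oracle is called at points $x\in Q$. It returns $f(x)$ and the derivatives
of order at most $p$; for $p=0$, it returns $f(x)$ and a subgradient. Our
lower bounds remain true if it reveals the whole germ of $f$ at $x$. A method
knows $E$ and $Q$, may use a random seed, and outputs a point $\bar x\in Q$.
Only oracle calls are counted. We put
\[
\Err_p(k;Q)\Def\inf_{\text{methods with $k$ calls}}\ \sup_{f\in\mathscr F_p}
\ \bigl(\Ex f(\bar x)-f^*\bigr).
\]
For a family $\cG$ of pairs $(E,Q)$, the \emph{dimension-free error}
$\Err_p(k;\cG)$ is the supremum of $\Err_p(k;Q)$ over the family. A family of
spaces, each taken with $Q=B$, is denoted by $\cX$.

A \emph{prox function} is a lower semicontinuous convex function
$d:Q\to[0,1]$. Its modulus of convexity is
\[
\omega_d(t)\Def\inf\Bigl\{\tfrac12d(x)+\tfrac12d(y)-d\bigl(\tfrac{x+y}2\bigr):\
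x,y\in Q,\ \|x-y\|>t\Bigr\},
\]
with $\inf\emptyset=+\infty$. We say that $d$ has \emph{degree $q$ with
constant} $\sigma>0$ if $\omega_d(t)\ge\sigma t^q$ for all $t>0$. This implies
$\beta_d(x;y)\ge2\sigma\|x-y\|^q$ for any choice of a subgradient at $x$.
Define
\[
q(\cG)\Def\inf\left\{q\ge2:\
\begin{array}{l}\text{there is $\sigma>0$ such that every pair in $\cG$ has}\\
\text{a prox function of degree $q$ with constant $\sigma$}\end{array}\right\}
\in[2,\infty].
\]

Finally, let $h_Q(g)\Def\max\{0,\max_{x\in Q}\la g,x\ra\}$, so that
$h_B=\|\cdot\|_*$, and let
\begin{equation}\label{tau}
\tau_n(Q)\Def\sup\bigl(\Ex\,h_Q(M_n)^2\bigr)^{1/2}.
\end{equation}
The supremum is over all martingales $0=M_0,M_1,\dots,M_n$ in $E^*$, on finite
probability spaces, with $\|M_i-M_{i-1}\|_*\le1$. Clearly, $\tau_n(Q)$ is
nondecreasing in $n$ and does not exceed $n$.

\section{Contracting level method}\label{sec-up}

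We need the upper bound on a general set $Q$ and for a general modulus. The
following scheme uses the contraction of \cite{DN,DN2} within an accelerated
level method \cite{La}. The rule of rejecting long moves is taken from
\cite{Lo}.

\begin{center}
\fbox{\begin{minipage}{0.9\linewidth}
\textbf{Algorithm 1. Contracting Level Method}

\smallskip
\textbf{Input:} level $\ell$, radius $\alpha>0$, integer $N\ge1$.

Set $V:=Q$, choose $v\in\Argmin_Qd$, and set $x_0:=v$, $j:=0$.

\smallskip
\textbf{While} $j<N$:
\begin{enumerate}\itemsep1pt
\item Set $\gamma_j:=\frac{p+1}{j+p+1}$ and $y:=(1-\gamma_j)x_j+\gamma_jv$.
\item Find $T\in\Argmin\{\Omega_p(f,y;z):z\in Q,\ \|z-y\|\le\gamma_j\alpha\}$.
For $p=0$, take $T:=y$. Get $f(T)$ and $g\in\partial f(T)$.
\item Set $V:=\{u\in V: f(T)+\la g,u-T\ra\le\ell\}$. If $V=\emptyset$, stop and
report that $f^*>\ell$.
\item Find $v_+\in\Argmin_Vd$. If $\|v_+-v\|\le\alpha$, \emph{accept}: set
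$x_{j+1}:=T$ and $j:=j+1$.
\item Set $v:=v_+$.
\end{enumerate}
\textbf{Return} $x_N$.
\end{minipage}}
\end{center}

\begin{theorem}[convergence of the method]\label{th-up}
Let $f\in\mathscr F_p$ and $N\ge1/\omega_d(\alpha)$. Put
\[
\delta=2(p+1)^{p+1}\,\alpha^{p+1}N^{-p}.
\]
After at most $6N$ oracle calls, Algorithm~1 either correctly reports that
$f^*>\ell$ or returns a point with $f(x_N)\le\ell+\delta$. Consequently,
\begin{equation}\label{up}
\Err_p\bigl(1+6N\lceil\log_2(2+2/\delta)\rceil;\,Q\bigr)\le4\delta ,
\end{equation}
and this bound is attained by a deterministic method.
\end{theorem}

\begin{proof}
Every $u\in Q$ with $f(u)\le\ell$ stays in $V$, so the report is correct.

The value $d(v)$ never decreases. The midpoint of $v$ and $v_+$ belongs to the
set on which $v$ minimizes $d$. Hence, at a rejected iteration,
\[
d(v)\le\tfrac12d(v)+\tfrac12d(v_+)-\omega_d(\alpha),
\]
and $d(v)$ grows by at least $2\omega_d(\alpha)$. There are therefore at most
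$N/2$ rejected iterations, and at most $3N$ iterations in total. Each of them
needs two calls.

Consider an accepted iteration and put $y_+=(1-\gamma_j)x_j+\gamma_jv_+$. This
point is feasible for the problem in step~2. For $p\ge1$, the optimality
condition for $T$ and \eqref{taylor} give
\[
\la g,y_+-T\ra\ge-(\gamma_j\alpha)^p\|y_+-T\|\ge-2(\gamma_j\alpha)^{p+1}.
\]
For $p=0$, the same bound follows from $\|g\|_*\le1$. By convexity and since
$v_+\in V$,
\[
f(T)+\la g,y_+-T\ra\le(1-\gamma_j)f(x_j)+\gamma_j\ell .
\]
Thus $f(x_{j+1})-\ell\le(1-\gamma_j)(f(x_j)-\ell)+2(\gamma_j\alpha)^{p+1}$. Let
$A_j=j(j+1)\cdots(j+p)$. Then $A_{j+1}(1-\gamma_j)=A_j$ and
$A_{j+1}\gamma_j^{p+1}\le(p+1)^{p+1}$. Multiplying by $A_{j+1}$ and summing, we
obtain
\[
A_N(f(x_N)-\ell)\le2N(p+1)^{p+1}\alpha^{p+1}.
\]
Since $A_N\ge N^{p+1}$, the first claim follows.

For \eqref{up}, make one call and minimize the Taylor polynomial over $Q$. By
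\eqref{taylor}, this gives a point $\bar x$ and an interval of length $4$
containing both $f^*$ and $f(\bar x)$. Run Algorithm~1 with $\ell$ at the
midpoint of the interval. Either $\ell$ becomes the lower end, or
$\ell+\delta$ becomes the upper end and $x_N$ replaces $\bar x$. The length $w$
becomes at most $w/2+\delta$, so after $i$ runs it is at most
$4\cdot2^{-i}+2\delta$.
\end{proof}

\begin{corollary}\label{cor-up}
If $d$ has degree $q$ with constant $\sigma$, then for all $k\ge2$
\[
\Err_p(k;Q)\le C\Bigl(\frac{\ln k}{k}\Bigr)^{p+\frac{p+1}{q}},
\]
where $C$ depends only on $p$, $q$, and $\sigma$. For an arbitrary set $Q$,
the same bound holds with the exponent $p$ and with $C$ depending only on $p$.
\end{corollary}
\begin{proof}
Take $\alpha=(\sigma N)^{-1/q}$ in the first case. In the second case, take
$d\equiv0$ and $\alpha=2$, so that $\omega_d(\alpha)=+\infty$.
\end{proof}

\section{Lower bound from martingales}\label{sec-low}

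In this section, we show that a method for problem \eqref{problem} imposes an
inequality on all martingales in $E^*$.

First, we need a smooth version of the maximum in \eqref{classical} that
ignores small entries exactly. Smoothings with this purpose appear in
\cite{GN,GKNS,CGM}. The one below has a short analysis. For $m\ge1$, put
\[
r=r_m\Def p+2+\lceil\ln m\rceil,\qquad \psi(t)\Def\max\{0,1+t/r\}^r .
\]
For $1\le i\le m$ and $z\in\R^m$, define $\phi_i(z)$ as the root $t$ of the
equation
\[
\sum_{l=1}^i\psi(z_l-t)=1 .
\]

\begin{lemma}\label{lem-smooth}
The functions $\phi_i$ are well defined and convex, and
\begin{equation}\label{phi-max}
\max_{l\le i}z_l\le\phi_i(z)\le\max_{l\le i}z_l+r .
\end{equation}
If $z_j\le z_i-r$ for all $j>i$, then $\phi_m(z)=\phi_i(z)$. Moreover, $\phi_i$
is $p+1$ times continuously differentiable, and $\|D^{p+1}\phi_i(z)\|\le C_p$
with respect to the $\ell_\infty$-norm, where $C_p$ depends only on $p$.
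\end{lemma}

\begin{proof}
The function $\Theta(z,t)=\sum_{l\le i}\psi(z_l-t)$ is jointly convex, and it
is strictly decreasing in $t$ while positive. It is at least $1$ at
$t=\max_{l\le i}z_l$ and vanishes at $t=\max_{l\le i}z_l+r$. This proves
existence, uniqueness, and \eqref{phi-max}. The epigraph of $\phi_i$ is the
convex set $\{\Theta\le1\}$. If $z_j\le z_i-r$, then $\psi(z_j-\phi_i(z))=0$,
which proves the second claim.

Let $t=\phi_i(z)$ and $w_l=\max\{0,1+(z_l-t)/r\}$, so that $\sum_lw_l^r=1$.
Note that $\psi$ has $r-1\ge p+1$ continuous derivatives. For
$1\le j\le p+1$, H\"older's inequality gives
\[
\sum_l|\psi^{(j)}(z_l-t)|\le\sum_lw_l^{r-j}\le m^{j/r}\le e^j,
\qquad
-\partial_t\Theta(z,t)=\sum_lw_l^{r-1}\ge1 .
\]
Hence the implicit function theorem applies, and
$\|D^j\Theta(z,t)\|\le(2e)^j$ in the $\ell_\infty$-norm. Differentiate the
identity $\Theta(z,\phi_i(z))=1$ exactly $j$ times. This expresses
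$\partial_t\Theta\cdot D^j\phi_i$ as a sum of terms whose number depends only
on $j$. Each term is a derivative of $\Theta$ of order at most $j$, composed
with derivatives of $\phi_i$ of order less than $j$. Induction on $j$ completes
the proof.
\end{proof}

Let $\cA_0\subseteq\dots\subseteq\cA_k$ be a filtration on a finite probability
space, and let $G_t\in E^*$ be $\cA_t$-measurable. We call $G_1,\dots,G_k$
\emph{$s$-subgaussian} if
\begin{equation}\label{subg}
\Pb\bigl(|\la G_t,x\ra|>u\mid\cA_{t-1}\bigr)\le2e^{-u^2/(2s^2)},
\qquad x\in B,\quad u>0,\quad 1\le t\le k .
\end{equation}
This condition does not require independence, and the norms $\|G_t\|_*$ may be
much larger than $s$. Put $c_p\Def1/(4\cdot8^pC_p)$.

\begin{lemma}\label{lem-chain}
Let $m\ge1$ and $\alpha>0$ satisfy
\begin{equation}\label{fast}
\Err_p(m-1;Q)<\frac{c_p\,\alpha^{p+1}}{(mr_m)^p}.
\end{equation}
Let $G_1,\dots,G_k$ be $s$-subgaussian. Fix $\Lambda>0$ and indices
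$t_1<\dots<t_m$. Denote by $A$ the event that there is $x\in Q$ with
\[
\|G_{t_i}\|_*\ge\Lambda,\qquad \la G_{t_i},x\ra\ge\alpha\|G_{t_i}\|_*,
\qquad i=1,\dots,m .
\]
Then
\[
\Pb(A)\le4m^2\exp\Bigl(-\frac{\alpha^2\Lambda^2}{800\,m^2s^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Put $\Delta=\alpha/(4m)$ and $\mu=\Delta/(2r)$, and define
\[
g_i=-\frac{G_{t_i}}{\max\{\Lambda,\|G_{t_i}\|_*\}},\qquad
z_i(x)=\la g_i,x\ra-i\Delta,\qquad
f_i(x)=\frac{\mu^{p+1}}{C_p}\,\phi_i\Bigl(\frac{z(x)}{\mu}\Bigr).
\]
Since $\|g_i\|_*\le1$, Lemma~\ref{lem-smooth} shows that $f\Def f_m$ belongs to
$\mathscr F_p$. The function $f_i$ depends only on $g_1,\dots,g_i$.

Take a method with $m-1$ calls whose expected error on every function in
$\mathscr F_p$ is less than the right-hand side of \eqref{fast}. Let its seed
be independent of $\cA_k$. Consider an auxiliary run in which the $i$-th call
is answered using $f_i$. (If the answers become inconsistent, let the method
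continue with any fixed point of $Q$.) Denote the query points by
$x_1,\dots,x_{m-1}$ and the output by $x_m$.

For $j\ge i$, the point $x_i$ is determined by the seed and $\cA_{t_j-1}$. Let
$U$ be the event that $|\la g_j,x_i\ra|\le\Delta/5$ for all $i\le j\le m$. By
\eqref{subg},
\begin{equation}\label{U}
\Pb(U^c)\le2m^2\exp\Bigl(-\frac{\Delta^2\Lambda^2}{50s^2}\Bigr).
\end{equation}
On $U$, for all $j>i$ we have
\[
z_j(x_i)\le z_i(x_i)-\tfrac35\Delta<z_i(x_i)-r\mu .
\]
By Lemma~\ref{lem-smooth}, $f=f_i$ in a neighborhood of $x_i$. Hence, on $U$,
the auxiliary run coincides with the true run on $f$.

Suppose that both $A$ and $U$ occur. Then
$z_m(x_m)\ge-\Delta/5-m\Delta\ge-\alpha/2$. At the point $x$ from the
definition of $A$, we have $z_i(x)\le-\alpha-\Delta$ for all $i$. Using
\eqref{phi-max} and $r\mu<\Delta$, we get
\[
f(x_m)-f^*\ge\frac{\mu^p}{C_p}\cdot\frac\alpha2=\frac{2c_p\,\alpha^{p+1}}{(mr)^p}.
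\]
The event $A$ and the function $f$ are determined by $G_1,\dots,G_k$. Fix an
outcome in $A$. By Markov's inequality, the true run has such a large error
with probability at most $1/2$ over the seed. Therefore
$\Pb(U^c)\ge\Pb(A)/2$, and it remains to use \eqref{U}.
\end{proof}

Now fix an order $p$ and a family $\cG$. We convert the errors into margins:
\begin{equation}\label{margins}
\begin{gathered}
\xi_m\Def\Bigl(\frac{(mr_m)^p}{c_p}\,\Err_p(m-1;\cG)\Bigr)^{\frac1{p+1}},\qquad
\alpha_m\Def\min\Bigl\{1,\ \min_{j\le m}\bigl(\xi_j+\tfrac1j\bigr)\Bigr\},\\
\rho_k\Def\Bigl(k\sum_{m=1}^k\alpha_m^2\Bigr)^{1/2}.
\end{gathered}
\end{equation}
The sequence $\alpha_m$ is nonincreasing, and $1/m\le\alpha_m\le1$. The rate
\eqref{rate} corresponds, up to logarithms, to $\xi_m\approx m^{-1/q}$ and
$\rho_k\approx k^{1-1/q}$.

\begin{theorem}[methods bound martingales]\label{th-key}
For every pair $(E,Q)\in\cG$ and all integers $k,b\ge1$,
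\begin{equation}\label{key}
\tau_{kb}(Q)\le\rho_k\,\tau_b(B)+60k^4\sqrt b .
\end{equation}
\end{theorem}

\begin{proof}
Take a martingale from \eqref{tau} with $n=kb$, and put
$G_t=M_{tb}-M_{(t-1)b}$. By the Azuma--Hoeffding inequality, $G_1,\dots,G_k$ is
$\sqrt b$-subgaussian. Each $G_t$ is the final value of a martingale with $b$
increments, so $\Ex\|G_t\|_*^2\le\tau_b(B)^2$.

For a nonempty set $S\subseteq\{1,\dots,k\}$ and $\Lambda>0$, let
$A_S(\Lambda)$ be the event that there is $x\in Q$ with
\[
\|G_t\|_*\ge\Lambda,\qquad\la G_t,x\ra>\alpha_{|S|}\|G_t\|_*,\qquad t\in S .
\]
If $\alpha_{|S|}=1$, this event is empty. Otherwise, $\alpha_{|S|}>\xi_j$ for
some $j\le|S|$. Then \eqref{fast} holds with $m=j$ and $\alpha=\alpha_{|S|}$,
and we can apply Lemma~\ref{lem-chain} to any $j$ elements of $S$. Since
$\alpha_{|S|}\ge1/k$, in both cases
\[
\Pb(A_S(\Lambda))\le4k^2\exp\Bigl(-\frac{\Lambda^2}{800k^4b}\Bigr).
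\]
These events shrink as $\Lambda$ grows. Let $\Lambda_*$ be the supremum of
those $\Lambda$ for which at least one of them occurs, and let $\Lambda_*=0$ if
there is no such $\Lambda$. A union bound over the $2^k$ sets $S$ and
integration of the tail give
\begin{equation}\label{Lambda}
\Ex\Lambda_*^2\le800k^4b\,\bigl(1+\ln(2^{k+2}k^2)\bigr)\le3600\,k^5b .
\end{equation}

Fix an outcome and a point $x\in Q$. The blocks with $\|G_t\|_*\le\Lambda_*$
contribute at most $k\Lambda_*$ to $\la M_{kb},x\ra$. For the other blocks,
arrange the ratios $\la G_t,x\ra/\|G_t\|_*$ in decreasing order. The $m$-th
ratio is at most $\alpha_m$. Indeed, otherwise the indices of the first $m$
ratios would form a set $S$ for which $A_S(\Lambda)$ occurs with
$\Lambda=\min_{t\in S}\|G_t\|_*>\Lambda_*$. By the Cauchy--Schwarz inequality,
\[
h_Q(M_{kb})\le k\Lambda_*+\Bigl(\sum_{m=1}^k\alpha_m^2\Bigr)^{1/2}
\Bigl(\sum_{t=1}^k\|G_t\|_*^2\Bigr)^{1/2}.
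\]
Taking $L_2$-norms and using \eqref{Lambda}, we obtain \eqref{key}.
\end{proof}

Inequality \eqref{key} is useful when $\tau_b$ is much larger than $\sqrt b$.
The remaining case is covered by the Euclidean lower bound, which holds in
every space of large dimension. For completeness, we derive it from the same
lemma.

\begin{corollary}\label{cor-eucl}
If the dimensions in $\cX$ are unbounded, then $\xi_m\ge1/(2\sqrt m)$ for all
$m\ge1$.
\end{corollary}

\begin{proof}
Fix $m$ and $b$. By Dvoretzky's theorem \cite{Dv}, for some $E\in\cX$ there are
$e_1,\dots,e_{mb}\in E^*$ with
\[
\tfrac12\|a\|_2\le\Bigl\|\sum_ia_ie_i\Bigr\|_*\le\|a\|_2,\qquad a\in\R^{mb}.
\]
Split the indices into $m$ blocks of size $b$. Let $G_t$ be the sum of
$\varepsilon_ie_i$ over the $t$-th block, with independent random signs
$\varepsilon_i$. Since $\sum_i\la e_i,x\ra^2\le1$ on $B$, this sequence is
$1$-subgaussian. Also, $\sqrt b/2\le\|G_t\|_*\le\sqrt b$.

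Every convex combination of the $G_t$ has norm at least $\frac12\sqrt{b/m}$. By
separation, some $x\in B$ satisfies $\la G_t,x\ra\ge\frac12\sqrt{b/m}$ for all
$t$. Thus the event $A$ of Lemma~\ref{lem-chain} is certain for
$\alpha=1/(2\sqrt m)$ and $\Lambda=\sqrt b/2$. For large $b$, this contradicts
the conclusion of the lemma, so \eqref{fast} must fail.
\end{proof}

\section{Construction of the prox function and complexity bounds}\label{sec-main}

We now pass from a bound on $\tau_n$ to a prox function. The next lemma is a
variant of Pisier's renorming argument \cite{Pi}; see also \cite{SST}.

\begin{lemma}\label{lem-prox}
Let positive integers $n_j$ satisfy $\tau_{n_j}(Q)\le2^{-j-1}n_j$ for all
$j\ge0$. Then $Q$ has a prox function with
\begin{equation}\label{modulus}
\omega_d(2^{1-j})\ge\frac1{2(j+1)(j+2)\,n_j},\qquad j\ge0 .
\end{equation}
In particular, if $\tau_n(Q)\le An^{1-\theta}$ for all $n$, with
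$0<\theta<1/2$, then for each $q>1/\theta$ there is a prox function of degree
$q$ whose constant depends only on $A$, $\theta$, and $q$.
\end{lemma}

\begin{proof}
Fix $j$, and put $\lambda=2^{-j}$ and $n=n_j$. A \emph{tree} with root $x$ is a
finite random sequence in $Q$ of the form
\[
x_0=x,\qquad x_i=x_{i-1}+\varepsilon_iu_i,\quad 1\le i\le I,
\]
where the $\varepsilon_i$ are independent random signs and $u_i$ is a function
of $\varepsilon_1,\dots,\varepsilon_{i-1}$. Call step $i$ \emph{long} if
$\|u_i\|\ge\lambda$, and let $Z$ be the number of long steps.

If step $i$ is one of the first $n$ long steps, choose $w_i\in E^*$ with
$\|w_i\|_*=1$ and $\la w_i,u_i\ra=\|u_i\|$. Otherwise, put $w_i=0$. The choice
depends only on the signs preceding $\varepsilon_i$. Let
$M=\sum_i\varepsilon_iw_i$. Observe the partial sums of $M$ at the first $n$
long steps, using time $I$ in place of the missing ones. By optional sampling,
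this gives a martingale with $n$ increments of norm at most one that ends at
$M$. Hence,
\[
\lambda\,\Ex\min\{Z,n\}\le\sum_i\Ex\la w_i,u_i\ra=\Ex\la M,x_I\ra
\le\tau_n(Q)\le\lambda n/2 .
\]
Thus $\Pb(Z\ge n)\le1/2$. Applying this to the subtree that starts after each
group of $n$ long steps, we get $\Pb(Z\ge ln)\le2^{-l}$ for all integers
$l\ge0$. Therefore $\Ex Z\le2n$.

Let $H(x)\in[0,2n]$ be the supremum of $\Ex Z$ over all trees with root $x$.
Trees with roots $x$ and $y$ can be padded with zero steps to the same depth
and joined at the midpoint. Consequently,
\[
H\bigl(\tfrac{x+y}2\bigr)\ge\tfrac12H(x)+\tfrac12H(y)
+\begin{cases}1,&\|x-y\|\ge2\lambda,\\0,&\text{otherwise}.\end{cases}
\]
Let $d_j$ be the lower semicontinuous envelope of $1-H/(2n)$ on $Q$. Passing to
the limit along sequences that realize $d_j(x)$ and $d_j(y)$, we see that
$d_j$ is midpoint convex, and hence convex, and that
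$\omega_{d_j}(2\lambda)\ge1/(2n)$. Then
\[
d=\sum_{j\ge0}\frac{d_j}{(j+1)(j+2)}
\]
is a prox function satisfying \eqref{modulus}.

For the last claim, take $n_j=\lceil(2^{j+1}A)^{1/\theta}\rceil$. Since
$\omega_d$ is nondecreasing, \eqref{modulus} gives
$\omega_d(t)\ge c\,t^{1/\theta}/\ln^2(4/t)$ for $0<t\le2$, with
$c=c(A,\theta)>0$.
\end{proof}

For unit balls, inequality \eqref{key} can be iterated. As a result, the
performance of methods with a bounded number of calls controls all scales.

\begin{lemma}\label{lem-iter}
Suppose that for a family $\cX$ we have $\rho_k\le k^{1-\theta}$ for some
$k\ge2$ and $0<\theta<1/2$. Then $q(\cX)\le1/\theta$.
\end{lemma}

\begin{proof}
Let $E\in\cX$ and $t_j=\tau_{k^j}(B)\,k^{-j(1-\theta)}$. Then $t_0\le1$, and
\eqref{key} with $b=k^j$ gives
\[
t_{j+1}\le t_j+60k^4\,k^{-j(1/2-\theta)} .
\]
Thus $t_j$ is bounded by a constant depending only on $k$ and $\theta$. By
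monotonicity, $\tau_n(B)\le An^{1-\theta}$ for all $n$, with $A=A(k,\theta)$.
It remains to apply Lemma~\ref{lem-prox}.
\end{proof}

We can now prove the main result.

\begin{theorem}[unit balls]\label{th-main}
Let $\cX$ be any family of finite-dimensional normed spaces of unbounded
dimension, and let $q=q(\cX)$. Then, for every integer $p\ge0$,
\begin{equation}\label{main}
\Err_p(k;\cX)=k^{-p-\frac{p+1}{q}+o(1)},\qquad k\to\infty .
\end{equation}
The upper bound is attained by a deterministic method. If $q=\infty$, then
moreover $\Err_p(k;\cX)\ge c\,(k\ln k)^{-p}$ for all $k\ge2$, where $c>0$
depends only on $p$.
\end{theorem}

\begin{proof}
The upper bound is Corollary~\ref{cor-up}. Put $\theta=1/q$. In view of
\eqref{margins}, the lower bound means that $\xi_m\ge m^{-\theta-o(1)}$. We
distinguish three cases.

\emph{1. $q=2$.} This is Corollary~\ref{cor-eucl}.

\emph{2. $q=\infty$.} If $\alpha_m<1$ for some $m$, then $m\ge2$ and
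$\rho_m<m$. Lemma~\ref{lem-iter} would then give $q<\infty$. Hence
$\xi_m\ge1-1/m$ for all $m$, which proves the last claim of the theorem.

\emph{3. $2<q<\infty$.} Assume that for some $\delta>0$ we have
\begin{equation}\label{contra}
\xi_m\le m^{-\theta-\delta}
\end{equation}
for infinitely many $m$. We may suppose that $\theta+\delta<1/2$. Choose
$\eta>0$ so small that
\[
\frac{1-2\theta+2\eta}{1+\delta}<1-2\theta,
\]
and then choose $\theta'\in(\theta,1/2)$ such that the left-hand side is less
than $1-2\theta'$. By Corollary~\ref{cor-up}, $\alpha_j\le Cj^{-\theta+\eta}$
for all $j$. Take $m$ from \eqref{contra} and $k=\lceil m^{1+\delta}\rceil$.
For $j\ge m$ we have $\alpha_j\le2m^{-\theta-\delta}$. Hence,
\[
\sum_{j=1}^k\alpha_j^2\le C'm^{1-2\theta+2\eta}+8m^{1-2\theta-\delta}
\le(C'+8)\,k^{\frac{1-2\theta+2\eta}{1+\delta}},
\]
where $C'$ does not depend on $m$. For large $m$, this is at most
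$k^{1-2\theta'}$, so that $\rho_k\le k^{1-\theta'}$. Lemma~\ref{lem-iter} gives
$q\le1/\theta'<q$, a contradiction.
\end{proof}

The theorem has the following consequence for an individual norm.

\begin{corollary}\label{cor-one}
For all $p\ge0$, $A>0$, and $2\le s<q<\infty$, there is $\sigma>0$ with the
following property. If a finite-dimensional normed space satisfies
\[
\Err_p(k;B)\le A\,k^{-p-\frac{p+1}{s}},\qquad k\ge1,
\]
then its unit ball has a prox function of degree $q$ with constant $\sigma$.
\end{corollary}
\begin{proof}
Let $\cX$ consist of all such spaces and all Euclidean spaces. By
Corollary~\ref{cor-up}, $\Err_p(k;\cX)\le k^{-p-(p+1)/s+o(1)}$. Hence
\eqref{main} gives $q(\cX)\le s$.
\end{proof}

If we start from a method for nonsmooth problems, the loss is only
logarithmic.

\begin{corollary}
Let $\Err_0(k;\cX)=O(k^{-1/q})$ with $2<q<\infty$. Then every space in $\cX$
has a prox function with which, for every $p\ge0$, the method of
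Theorem~\ref{th-up} has error $O(k^{-p-(p+1)/q}\ln^Ck)$. The constants do not
depend on the space.
\end{corollary}
\begin{proof}
Put $\theta=1/q$. For the order $p=0$, we have $\rho_k\le C_1k^{1-\theta}$. Let
$t_l=\tau_{2^l}(B)\,2^{-l(1-\theta)}$. By \eqref{key} with $k=2^i$ and $b=2^l$,
\[
t_{l+i}\le C_1t_l+60\qquad\text{whenever}\quad1\le i\le(1/2-\theta)\,l/4 .
\]
Any large $l$ is reached from a bounded index in $O(\ln l)$ such steps. Hence
$t_l=O(l^{C_2})$ and $\tau_n(B)=O(n^{1-\theta}\ln^{C_2}n)$. By
\eqref{modulus}, there is a prox function with
$\omega_d(t)\ge c\,t^q/\ln^{C_3}(4/t)$ for $0<t\le2$. Substitute this into
\eqref{up}.
\end{proof}

For a general set $Q$, inequality \eqref{key} cannot be iterated, since its two
sides involve different sets. A single application still tells us when
acceleration is possible.

\begin{theorem}[arbitrary feasible sets]\label{th-gen}
Let $\cG$ be any family of pairs $(E,Q)$.
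\begin{enumerate}
\item If the sets in $\cG$ have prox functions whose moduli are bounded below
by a common positive function on $(0,2]$, then $\Err_0(k;\cG)\to0$. Otherwise,
for every $p\ge0$ there is $c>0$ such that $\Err_p(k;\cG)\ge c\,(k\ln k)^{-p}$
for all large $k$.
\item For every $p\ge0$, we have $\Err_p(k;\cG)=O(k^{-p-\eta})$ with some
$\eta>0$ if and only if $q(\cG)<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
The upper bounds follow from Theorem~\ref{th-up} and Corollary~\ref{cor-up}.
For the converse, use \eqref{key} with $b=k^8$ and $\tau_b(B)\le b$:
\begin{equation}\label{poly}
\frac{\tau_{k^9}(Q)}{k^9}\le\Bigl(\frac1k\sum_{m=1}^k\alpha_m^2\Bigr)^{1/2}+\frac{60}{k}.
\end{equation}
If the lower bound in item~1 fails for some $p$, then $\liminf\xi_m=0$, and so
$\alpha_m\to0$. The right-hand side of \eqref{poly} then tends to zero. Hence
the numbers $n_j$ in Lemma~\ref{lem-prox} can be chosen the same for the whole
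family, and \eqref{modulus} gives a common modulus.

If $\Err_p(k;\cG)=O(k^{-p-\eta})$, then $\alpha_m=O(m^{-\eta'})$ for some
$\eta'\in(0,1/2)$. By \eqref{poly} and monotonicity,
$\tau_n(Q)\le An^{1-\eta'/9}$ with $A$ independent of the pair.
Lemma~\ref{lem-prox} gives $q(\cG)<\infty$.
\end{proof}

\section{Examples}\label{sec-ex}

\begin{example}[Banach spaces]\label{ex-banach}
Let $\cX$ be the family of finite-dimensional subspaces of an
infinite-dimensional Banach space $X$. Then $q(\cX)$ is the infimum of those
$q$ for which $X$ has an equivalent norm with modulus of convexity of power
type $q$.

Indeed, a multiple of the $q$-th power of such a norm is a prox function of
degree $q$. Conversely, a pointwise limit of the prox functions along an
ultrafilter on the subspaces gives a convex function $d$ of degree $q$ on the
unit ball of $X$, with values in $[0,1]$. We may take it even. The set
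$K=\{x:d(x)+4\|x\|\le2\}$ lies between the balls of radii $1/4$ and $1/2$, and
$d$ is Lipschitz continuous on the ball of radius $3/4$. So, for $x,y\in K$,
the set $K$ contains a ball of radius proportional to $\|x-y\|^q$ around
$(x+y)/2$. Its gauge is the required norm.

By the theorems of Enflo \cite{En} and Pisier \cite{Pi}, such a norm exists for
some finite $q$ exactly when $X$ is superreflexive. Therefore, superreflexivity
is necessary and sufficient for dimension-free convergence on nonsmooth
problems, and also for a rate $O(k^{-p-\eta})$ with $\eta>0$ at any order $p$.
For $X=L_r$ with $1<r<\infty$, we have $q=\max\{2,r\}$ and recover the known
exponents. If $q=p+1$, then the exponent $p+1$ of the contracting proximal
scheme \cite{DN} is the best possible.
\end{example}

\begin{example}[spaces that look almost Euclidean]
For every $r>2$, there is a nonreflexive Banach space of Rademacher type $2$
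and cotype $r$; see James \cite{Ja} and Pisier and Xu \cite{PX}. It does not
contain the spaces $\ell_t^n$ uniformly for any $t>r$. Thus lower bounds
obtained by embedding $\ell_t^n$ do not exclude the rate \eqref{rate} with
$q=r$, which is close to the Euclidean one. However, a uniformly convex Banach
space is reflexive, so $q(\cX)=\infty$ by Example~\ref{ex-banach}. By
Theorem~\ref{th-main}, the error on nonsmooth problems does not even tend to
zero uniformly in the dimension, and the best rate for Lipschitz gradients is
$k^{-1+o(1)}$.
\end{example}

\begin{example}[small feasible sets]
Let $Q$ be the $\ell_1$-ball in a Euclidean space, so that $q(\cG)=2$. For
these problems, the optimal rate is $k^{-2p-1}$ up to factors logarithmic in
$k$ and the dimension \cite{Lo}. This is faster than \eqref{rate}. Hence, for
a set $Q$ unrelated to the norm, Theorem~\ref{th-gen} cannot be strengthened
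to a statement that prox functions give the optimal rate.
\end{example}

\section{Conclusion}\label{sec-con}

We have shown that one number, the best degree of a prox function, determines
the exponent of dimension-free convex minimization on the unit ball for all
orders of smoothness. Randomization and higher derivatives do not change this
exponent. The link between methods and geometry is inequality \eqref{key},
which holds for each norm separately with an absolute constant.

Our results concern oracle calls at feasible points. The prox function of
Lemma~\ref{lem-prox} need not be efficiently computable. We also do not
determine the factor $k^{o(1)}$ in \eqref{main}, the complexity of a fixed
space when $k$ is comparable with its dimension, or the exact rate for a
general pair $(E,Q)$. The last two questions seem to need a different
construction, because ours spends polynomially many martingale increments on
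each oracle call.

\end{document}
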